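\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Oof}{\mathcal{O}}
\newcommand{\network}{\textsc{Steiner Network}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title{Approximation schemes for survivable-network design with
  arbitrary requirements in minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We give approximation schemes for the general Steiner network
  problem, in which every pair of vertices may require any number of
  edge-disjoint paths, written in binary, and edges may be bought
  repeatedly. In edge-weighted graphs that exclude a fixed minor, a
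  randomized algorithm finds a $(1+\epsilon)$-approximation in
  quasi-polynomial time, $(n/\epsilon)^{\Oof(\epsilon^{-3}\log^3 n)}$.
  In graphs of bounded treewidth, a deterministic algorithm does so in
  polynomial time. Earlier schemes for planar graphs handled
  requirements of at most three. For unrestricted requirements, to our
  knowledge, no ratio below Jain's factor of two was known in either
  class.
\end{abstract}

\section{Introduction}

The sites of a communication network rarely need the same level of
service. A household needs one link and a hospital needs a backup,
while two data centers may need thousands of channels between them.
These needs cannot be planned separately without waste, because the
channels between large sites can be spread out so that they also serve
the small ones. This paper studies how to design such networks when the
underlying graph is planar or, more generally, excludes a fixed minor.

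In \network{} we are given a graph with edge lengths and an integer
\emph{requirement} $r(u,v)\ge 0$ for every pair of vertices. We seek a
shortest multiset of edges that contains $r(u,v)$ edge-disjoint paths
between $u$ and $v$, for each pair. Every copy of an edge is paid for.
Requirements in $\{0,1\}$ give Steiner forest, and requirements of the
form $\min\{c_u,c_v\}$ give survivable-network design with vertex
types. Jain~\cite{Jain} found a $2$-approximation for general graphs,
where the problem is APX-hard. It is NP-hard already in graphs of
treewidth three~\cite{BHM,Gassner}.

Approximation schemes have been obtained for small requirements. In
planar graphs there are polynomial-time approximation schemes (PTASes)
for Steiner tree~\cite{BKM}, for types in $\{0,1,2\}$~\cite{BK} and for
types in $\{0,1,2,3\}$~\cite{BZ}; the last two also allow repeated
edges. Borradaile, Demaine and Tazari~\cite{BDT} carried the first two
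to bounded genus and conjectured that their framework extends to
minor-free graphs. Bateni, Hajiaghayi and Marx~\cite{BHM} gave PTASes
for Steiner forest in bounded treewidth and bounded genus. For Steiner
tree in minor-free graphs, Cohen-Addad~\cite{CohenAddad} gave a
quasi-polynomial scheme, and Le~\cite{Le} recently gave a PTAS by
embedding these graphs into graphs of logarithmic treewidth.

We remove all restrictions on the requirements. Le's embedding reduces
this task to graphs of logarithmic treewidth, where two obstacles
remain. First, any number of pairs, each with its own requirement, may
be split by one separator, and a dynamic program cannot record how each
of them is served. Second, a partial solution behind a separator of
size $k$ is described by $2^k$ cut values. When $k$ is logarithmic,
there are far too many such descriptions to list. The known exact
algorithms for rooted requirements~\cite{CDELV,CDKL} do not help here,
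since their running time is at least exponential in the largest
requirement.

For the first obstacle we prove that, in any solution, $\Oof(k)$
\emph{hubs} represent all connections across a separator, at all levels
of connectivity at once. In some nearly optimal solution, the
assignment of terminals to hubs has a short description in terms of
nets. Nets of terminals were used for Steiner forest in~\cite{BHM}, and
the idea of charging the cost of merges to the levels of a shallow
decomposition comes from Feldmann and Lampis~\cite{FL}; see
also~\cite{EKM}. For the second obstacle we replace the cut values by a
list of $\Oof(\log n)$ multigraphs on the hubs, obtained by splitting
off edges. Our results are the following, where running times omit a
factor polynomial in the size of the input.

\begin{theorem}\label{thm:minor}
  For every fixed $q$ there is a randomized algorithm that, given
  $0<\epsilon<1$ and an instance of \network{} in an $n$-vertex
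  $K_q$-minor-free graph, runs in time
  $(n/\epsilon)^{\Oof(\epsilon^{-3}\log^3 n)}$ and returns a feasible
  solution. With probability at least $1/2$, its length is at most
  $1+\epsilon$ times the optimum.
\end{theorem}

\begin{theorem}\label{thm:tw}
  In $n$-vertex graphs of treewidth $k$, a $(1+\epsilon)$-approximate
  solution to \network{} can be found deterministically within each of
  the time bounds
  \[
    \text{\rm(a)}\ \ (n/\epsilon)^{2^{\Oof(k)}/\epsilon}
    \qquad\text{and}\qquad
    \text{\rm(b)}\ \ (n/\epsilon)^{\Oof(\epsilon^{-1}k^2\log n)} .
  \]
  In particular, the problem has a PTAS in graphs of bounded treewidth.
\end{theorem}

\section{Preliminaries}

The input graph $G=(V,E)$ is simple and connected, has $n\ge3$ vertices,
and has nonnegative edge lengths $\ell$. Distances in $G$ are denoted
by $\dist$. A \emph{network} is a loopless multigraph on $V$, which we
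identify with its vector $y$ of multiplicities. It is a network
\emph{in $G$} if it uses only edges of $E$, and its length is then
$\ell(y)=\sum_e\ell(e)y(e)$. We write $d_y(S)$ for the number of edges
of $y$ with exactly one end in $S$. The \emph{connectivity}
$\lambda_y(u,v)$ is the minimum of $d_y(S)$ over the sets $S$ that
separate $u$ from $v$, with $\lambda_y(u,u)=\infty$. A network in $G$ is
\emph{feasible} if $\lambda_y\ge r$, and $\OPT$ is the least length of a
feasible network. We use the inequalities
\begin{equation}\label{eq:trans}
  \lambda_y(u,w)\ge\min\{\lambda_y(u,v),\lambda_y(v,w)\}
\end{equation}
and $\lambda_{y+z}\ge\lambda_y+\lambda_z$. Reducing all multiplicities
above $R$ to $R$ preserves every requirement of value at most $R$.

We rely on four known theorems.

\begin{theorem}[Gomory and Hu~\cite{GH}]\label{thm:gh}
  For every network $y$ there is an edge-weighted tree $T$ on $V$ such
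  that $\lambda_y(u,v)$ is the least weight on the $u$--$v$ path of $T$,
  and the weight of each edge $e$ of $T$ equals $d_y(S)$, where $S$ is a
  component of $T-e$.
\end{theorem}

To \emph{split off} a vertex $s$ is to partition its edges into pairs,
replace each pair $us,sv$ by an edge $uv$, and discard loops. This
preserves the parities of the other degrees.

\begin{theorem}[Lov\'asz~\cite{Lovasz}, Mader~\cite{Mader}]\label{thm:split}
  If all degrees of a network are even, then any vertex $s$ can be split
  off without changing the connectivity between any two vertices other
  than $s$.
\end{theorem}

\begin{theorem}[Jain~\cite{Jain}]\label{thm:jain}
  In polynomial time one can find a feasible network whose length is at
  most $2\ell(z)$ for every real vector $z\ge0$ on $E$ with
  $\lambda_z\ge r$.
\end{theorem}

\begin{theorem}[Le~{\cite[Theorem~2]{Le}}]\label{thm:le}
  Let $q$ be fixed, let $G$ be $K_q$-minor-free, and let $0<\epsilon<1$.
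  In polynomial time one can sample an edge-weighted graph $G'$ on the
  vertex set $V$, of treewidth $\Oof(\epsilon^{-1}\log n)$, such that
  for all $u,v$ the distance $\dist_{G'}(u,v)$ is always at least
  $\dist(u,v)$ and has expectation at most $(1+\epsilon)\dist(u,v)$.
\end{theorem}

We use treewidth through rooted branch decompositions, which we call
\emph{hierarchies}. A hierarchy is a rooted binary tree whose leaves are
the edges of $G$. For a node $x$, let $E_x$ be the set of edges below
$x$ and let $V_x$ be the set of their ends. The \emph{boundary} $B_x$
consists of the vertices of $V_x$ that are incident to an edge outside
$E_x$. It is empty only at the root. The \emph{interior} is
$I_x=V_x\setminus B_x$. For a network $y$ in $G$, let $y_x$ be its
restriction to $E_x$. When an internal node $x$ is understood, the
subscripts $1$ and $2$ refer to its children. Thus
\[
  V_1\cap V_2\subseteq B_1\cap B_2,\qquad
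  B_x\cap V_i\subseteq B_i,\qquad
  I_i\subseteq I_x .
\]
Let $b=\max_x|B_x|$ and let $D$ be the number of levels of the tree.

If $G$ has treewidth $k$, a hierarchy with $b=\Oof(k)$ and
$D=\Oof(\log n)$ can be found in time $2^{\Oof(k)}n^{\Oof(1)}$. Compute
a binary tree decomposition of width $\Oof(k)$ and depth
$\Oof(\log n)$~\cite{BDDFLP,BH}. Assign each edge to one bag that
contains it, and hang from each bag a balanced binary tree on its edges.
Then discard subtrees without edges, suppress nodes with one child, and
split nodes with three children. Every boundary lies in a bag.

We assume that $1/\epsilon$ is an integer greater than one. It suffices
to reach the ratio $1+\Oof(\epsilon)$ with an absolute constant, since
$\epsilon$ can be rescaled.

\section{Nets, Hubs and Structure Theorem}

We first reduce the requirements to polynomial size. We then define a
small family of ways to assign terminals to hubs. The Structure Theorem
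states that some nearly optimal solution is compatible with this family.

\subsection{Preprocessing the requirements}

We apply the shifting technique~\cite{Baker} to the magnitudes of the
requirements. Put $s=1/\epsilon$ and $M=sn^2$.

\begin{center}\fbox{\begin{minipage}{0.95\linewidth}
  \noindent\textbf{Algorithm \textsc{Scale}$(G,r,\sigma)$.}\\
  \begin{tabular}{ll}
    \textit{Input.} & an instance $(G,r)$ and a shift $\sigma\in\{0,\dots,s-1\}$\\
    \textit{Output.} & a feasible network
  \end{tabular}
  \begin{enumerate}
  \item For $j\ge0$ let $m_j=js-\sigma$, and let \emph{band $j$} be the
    interval $[M^{m_j},M^{m_{j+1}})$. Set $\mu_0=1$ and
    $\mu_j=M^{m_j-1}$ for $j\ge1$.
  \item On the pairs whose requirement lies in band $j$, set $r_j=r$ if
    $j=0$ and $r_j=\lfloor r/\mu_j\rfloor-n^2$ if $j\ge1$. On all other
    pairs set $r_j=0$.
  \item For each nonzero $r_j$, find a $(1+\epsilon)$-approximate
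    solution $z_j$ to $(G,r_j)$.
  \item Find a solution $z'$ to $(G,\,r-\sum_j\mu_jr_j)$ by
    Theorem~\ref{thm:jain}.
  \item Return $z'+\sum_j\mu_jz_j$.
  \end{enumerate}
\end{minipage}}\end{center}

\begin{lemma}\label{lem:scale}
  Step~3 involves at most $n^2$ instances, each with requirements
  between $0$ and $M^{s+1}$. The output is feasible, and for some shift
  its length is at most $(1+13\epsilon)\OPT$.
\end{lemma}

\begin{proof}
  A requirement in band $j\ge1$ satisfies $M\le r/\mu_j<M^{s+1}$, and one
  in band $0$ is less than $M^s$. This gives the first claim. The output
  is feasible because connectivities are superadditive.

  Let $y$ be optimal and put
  $y^j(e)=\min\{\lfloor y(e)/\mu_j\rfloor,\ M^{m_{j+1}}/\mu_j\}$.
  Rounding down costs a cut less than $n^2$, and costs nothing when
  $j=0$. The cap exceeds every value of $r_j$. Hence $y^j$ is feasible
  for $r_j$.

  Fix an edge $e$ with $M^i\le y(e)<M^{i+1}$, let $y(e)$ lie in band
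  $j^*$, and consider the sum $\sum_j\mu_jy^j(e)$. Each term is at most
  $y(e)$. A term with $j>j^*$ vanishes unless $m_j=i+1$, which happens
  for only one shift. The terms with $j<j^*$ total at most
  $2M^{m_{j^*}}$. This is at most $2y(e)$, and it is at most
  $2y(e)/M\le2\epsilon y(e)$ except for the one shift with $m_{j^*}=i$.
  The average of the sum over all shifts is therefore at most
  $(1+5\epsilon)y(e)$. So for some shift,
  \[
    \sum_j\mu_j\ell(z_j)\le(1+\epsilon)(1+5\epsilon)\OPT .
  \]
  In step~4, a pair in band $0$ has requirement zero, and a pair in band
  $j\ge1$ has requirement at most $(n^2+1)\mu_j\le2n^2r/M=2\epsilon r$.
  The real vector $2\epsilon y$ meets these requirements, so
  $\ell(z')\le4\epsilon\OPT$. Adding the two bounds proves the lemma.
\end{proof}

We try all shifts. From now on we may thus assume that all requirements
are at most
\[
  R=M^{s+1}=(n/\epsilon)^{\Oof(1/\epsilon)} .
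\]

\subsection{Constructing the nets}

Fix a hierarchy. For a node $x$ and a vertex $u\in I_x$, let
\[
  a_x(u)=\max\{r(u,v):v\notin I_x\},
\]
with $a_x=0$ at the root. We call $u$ \emph{active} at $x$ if
$a_x(u)>0$. For $c=1,\dots,R$ let $U_x^c=\{u\in I_x:a_x(u)\ge c\}$.

Put $t=8bD/\epsilon$. We define a \emph{net} $Z_x^c\subseteq U_x^c$ and
a map $\nu_x^c:U_x^c\to Z_x^c$. If $|U_x^c|\le t$, the net is all of
$U_x^c$. Otherwise we pick $t$ vertices of $U_x^c$ one at a time, each
as far as possible from those already picked~\cite{Gonzalez}. The map
$\nu_x^c$ sends every vertex to a nearest net point. The nets depend
only on the input. The usual ball-packing argument bounds their radii.

\begin{lemma}\label{lem:net}
  If $y$ is feasible and $u\in U_x^c$, then
  $c\cdot\dist(u,\nu_x^c(u))\le4\ell(y_x)/t$.
\end{lemma}

\begin{proof}
  Let $\rho=\dist(u,\nu_x^c(u))$ and assume $\rho>0$. By the choice of
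  the net, $Z_x^c\cup\{u\}$ consists of $t+1$ points at pairwise
  distances at least $\rho$. Every vertex is at distance less than
  $\rho/2$ from at most one of them. So at least $t+1-b\ge t/2$ of the
  points are at distance at least $\rho/2$ from $B_x$.

  Let $p$ be such a point. A ball $S$ of radius less than $\rho/2$ around
  $p$ is connected and avoids $B_x$, so it lies in $I_x$. Since
  $a_x(p)\ge c$, we get $d_{y_x}(S)=d_y(S)\ge c$. Put
  $\phi_p(v)=\max\{0,\rho/2-\dist(p,v)\}$. Integrating over the radius
  gives
  \[
    c\rho/2\le\sum_{vw\in E_x}y(vw)\,|\phi_p(v)-\phi_p(w)| .
  \]
  For every edge $vw$ we have $\sum_p|\phi_p(v)-\phi_p(w)|\le\ell(vw)$.
  This is clear if only one term is nonzero. Otherwise the sum equals
  $\rho-\dist(p,v)-\dist(p',w)$ for two points with
  $\dist(p,p')\ge\rho$, and the triangle inequality applies. Summing over
  $p$ yields $(t/2)(c\rho/2)\le\ell(y_x)$.
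\end{proof}

\subsection{Structure Theorem}

\begin{definition}[Labels and Plans]\label{def:plan}
  A \emph{label} of a node $x$ consists of a set $H_x$ of \emph{hubs} and
  a map $\alpha_x$ from the vertices active at $x$ to $H_x$, with the
  following properties:
  \begin{enumerate}
  \item $B_x\subseteq H_x\subseteq V_x$ and $|H_x|\le2b$. At the root,
    $H_x=\emptyset$.
  \item There are \emph{thresholds} $1=c_1<\dots<c_m\le R$ with $m\le2b$,
    and maps $\beta_j:Z_x^{c_j}\to H_x$, such that
    $\alpha_x(u)=\beta_j(\nu_x^{c_j}(u))$, where $c_j$ is the largest
    threshold not exceeding $a_x(u)$.
  \end{enumerate}
  Let $J_x=H_1\cup H_2$ at an internal node and $J_x=V_x$ at a leaf. A
  \emph{plan} is a choice of labels with $H_x\subseteq J_x$ for all $x$.
\end{definition}

The labels of a node can be enumerated, and their number is at most
\begin{equation}\label{eq:labels}
  (n+1)^{2b}(R+1)^{2b}(2b)^{2bt}
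  =(n/\epsilon)^{\Oof(\epsilon^{-1}b^2\log 2b)} .
\end{equation}
At an internal node of a plan we have
\begin{equation}\label{eq:trace}
  J_x\cap V_i=H_i\qquad(i=1,2),
\end{equation}
because a hub of one child that lies in the other child is on the
boundary of both.

A plan replaces the original requirements by requirements inside the
sets $J_x$. For $u\in I_x$ define the \emph{proxy} $\pi_x(u)\in J_x$ as
follows. If $u$ is active at child $i$, then $\pi_x(u)=\alpha_i(u)$. If
$u$ is interior to no child, then $\pi_x(u)=u$. The \emph{local
requirements} at $x$ are:
\begin{itemize}
\item[(L1)] $\lambda_y(\pi_x(u),\alpha_x(u))\ge a_x(u)$ for every $u$
  active at $x$;
\item[(L2)] $\lambda_y(\pi_x(u),\pi_x(v))\ge r(u,v)$ for all
  $u,v\in I_x$ with $r(u,v)>0$ that are not interior to the same child.
\end{itemize}
If a vertex $u$ that occurs in one of these conditions is interior to
child $i$, then $a_i(u)$ is at least the right-hand side of the
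condition. In particular its proxy is defined. For distinct
$p,p'\in J_x$, let $r_x(p,p')\le R$ be the largest connectivity that
(L1) and (L2) ask of this pair. The function $r_x$ depends only on the
labels of $x$ and its children. A network in $G$ \emph{follows} the plan
if it meets the local requirements at every node.

\begin{observation}\label{obs:plan}
  A network $y$ in $G$ follows a plan if and only if it is feasible and
  \begin{equation}\label{eq:hub}
    \lambda_y(u,\alpha_x(u))\ge a_x(u)
    \quad\text{for every node $x$ and every $u$ active at $x$.}
  \end{equation}
\end{observation}

\begin{proof}
  Suppose that~\eqref{eq:hub} holds at the children of $x$. Then, in each
  condition at $x$, the connectivity between a vertex and its proxy is at
  least the right-hand side. By~\eqref{eq:trans}, (L1) is equivalent
  to~\eqref{eq:hub} at $x$, and (L2) is equivalent to
  $\lambda_y(u,v)\ge r(u,v)$. Every pair with a positive requirement
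  occurs in (L2) at the lowest node to which both vertices are interior.
  The claim follows by induction from the leaves.
\end{proof}

\begin{theorem}[Structure Theorem]\label{thm:structure}
  Some plan is followed by a network of length at most
  $(1+\epsilon)\OPT$ whose multiplicities are at most $R$.
\end{theorem}

The proof is given in Section~\ref{sec:structure}. We first show how the
theorem is used.

\section{Obtaining approximation schemes}

We describe two dynamic programs. Each finds a shortest network among
those that have multiplicities at most $R$ and follow some plan. By
Observation~\ref{obs:plan} and the Structure Theorem, this network is a
$(1+\epsilon)$-approximate solution. The first program runs in
polynomial time for constant treewidth. The second runs in
quasi-polynomial time even for logarithmic treewidth.

Both programs have the same form. Every node receives a \emph{state}
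that includes a label, and every leaf $e$ also receives a multiplicity
$y(e)\in\{0,\dots,R\}$. We require $H_x\subseteq J_x$, together with
further conditions that involve only a node and its children. A shortest
consistent choice is found by processing the nodes from the leaves
upward and trying all triples of states.

\subsection{Dynamic Programming over Cut Functions}

The first program records minimum cuts on both sides of a boundary, in
the spirit of~\cite{CDKL,HKNR}. A state of $x$ consists of a label and
two functions $f_x,g_x$ from the subsets of $H_x$ to $\{0,\dots,R\}$.
Their intended values are
\[
  f_x(X)=\min_{A\cap H_x=X}d_{y_x}(A),\qquad
  g_x(X)=\min_{A\cap H_x=X}d_{y-y_x}(A),
\]
where $A$ ranges over the subsets of $V$. In this subsection all minima
are truncated at $R$, and $f_x(S)$ and $g_x(S)$ stand for
$f_x(S\cap H_x)$ and $g_x(S\cap H_x)$.

For $S\subseteq J_x$ let $F_x(S)=f_1(S)+f_2(S)$ at an internal node and
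$F_x(S)=d_{y_x}(S)$ at a leaf. The conditions are as follows, with $S$
ranging over the subsets of $J_x$.
\begin{enumerate}
\item $f_x(X)=\min_{S\cap H_x=X}F_x(S)$.
\item At the root, $g_x=0$. At an internal node,
  $g_i(X)=\min_{S\cap H_i=X}\bigl(f_{3-i}(S)+g_x(S)\bigr)$ for $i=1,2$.
\item $F_x(S)+g_x(S)\ge r_x(p,p')$ whenever $S$ separates $p$ from $p'$.
\end{enumerate}
At an internal node, a vertex outside $J_x$ is incident to only one of
the edge sets $E_1$, $E_2$ and $E\setminus E_x$. The vertices of $J_x$
incident to these sets lie in $H_1$, $H_2$ and $H_x$, respectively,
by~\eqref{eq:trace} and $B_x\subseteq H_x$. Once $A\cap J_x$ is fixed,
the contributions of the three sets to the cut $A$ can therefore be
minimized independently. Hence condition~1 forces the intended $f_x$, by
induction from the leaves, and condition~2 forces the intended $g_x$, by
induction from the root. Condition~3 then says exactly that $y$ meets
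the local requirements at $x$.

\paragraph{Analysis of the running time.}
There are at most $(R+1)^{2\cdot4^b}$ pairs of functions. With
\eqref{eq:labels}, this gives $(n/\epsilon)^{2^{\Oof(k)}/\epsilon}$
states per node, and the running time is polynomial in that number. This
proves Theorem~\ref{thm:tw}(a).

\subsection{Dynamic Programming over Sketches}

Splitting off the interior of a node leaves a multigraph on few
vertices, which is much easier to describe than a cut function. However,
the splitting that preserves connectivities depends on the rest of the
network, so one such multigraph need not serve all local requirements.
We show that two for each ancestor are enough.

A \emph{sketch on $H$} is a network with at most $Rn^2$ edges, all of
which have both ends in $H$. For networks $P$ and $Q$ we write
$P\preceq Q$ if $d_P(S)\le d_Q(S)$ for all $S\subseteq V$. This relation
is transitive and is preserved by sums. We call $P$ \emph{routable} in
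$Q$ if the edges of $P$ can be replaced by pairwise edge-disjoint paths
of $Q$ with the same ends. In that case $P\preceq Q$, and $P$ has no
more edges than $Q$.

A state of a node $x$ with $d$ proper ancestors consists of a label, an
\emph{outer} sketch $O_x$ on $H_x$, and a list $L_x^1,\dots,L_x^{2d}$ of
\emph{inner} sketches on $H_x$. The outer sketch is capacity that $x$
may count on from the edges outside $E_x$. Each inner sketch is capacity
that $E_x$ must provide. The inner sketches need not be provided
simultaneously. We work with $2y$ so that all degrees are even. The last
two inner sketches of child $i$ are denoted by $A_i$ and $C_i$.

\begin{center}\fbox{\begin{minipage}{0.95\linewidth}
  \noindent\textbf{Conditions at a node $x$ with $d$ proper ancestors.}\\[1ex]
  If $x$ is the root, then $O_x=0$. If $x$ is internal, then
  \begin{itemize}
  \item[(S1)] $L_x^j\preceq L_1^j+L_2^j$ for $j=1,\dots,2d$;
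  \item[(S2)] $O_1\preceq O_x+A_2$ and $O_2\preceq O_x+A_1$;
  \item[(S3)] the network $O_x+C_1+C_2$ meets the requirements $2r_x$.
  \end{itemize}
  If $x$ is a leaf, then
  \begin{itemize}
  \item[(S4)] $L_x^j\preceq2y_x$ for $j=1,\dots,2d$;
  \item[(S5)] the network $O_x+2y_x$ meets the requirements $2r_x$.
  \end{itemize}
\end{minipage}}\end{center}

\begin{lemma}\label{lem:sketch}
  Fix a plan and a network $y$ in $G$ with multiplicities at most $R$.
  Sketches that satisfy these conditions exist if and only if $y$ follows
  the plan.
\end{lemma}

\begin{proof}
  Suppose that the sketches exist. By (S4), (S1) and induction from the
  leaves, $L_x^j\preceq2y_x$ for all $x$ and $j$. By (S2) and induction
  from the root, $O_x\preceq2(y-y_x)$. So every network $P$ tested in
  (S3) or (S5) satisfies $P\preceq2y$, and $y$ meets each $r_x$.

  Conversely, suppose that $y$ follows the plan. We choose the sketches
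  from the root downward and maintain three properties:
  \begin{itemize}
  \item[(i)] Every inner sketch of $x$ is routable in $2y_x$.
  \item[(ii)] The edges of $O_x$ have both ends in $B_x$. The network
    $\Gamma_x=O_x+2y_x$ has even degrees and at most $Rn^2$ edges.
  \item[(iii)] $\lambda_{\Gamma_x}(u,v)=2\lambda_y(u,v)$ for all
    $u,v\in V_x$.
  \end{itemize}
  They hold at the root, where $\Gamma_x=2y$ and the list is empty. At a
  leaf they imply (S4) and (S5). Let $x$ be an internal node at which
  they hold. All splitting below is done according to
  Theorem~\ref{thm:split}.

  \emph{The inherited sketches.} Take a routing of $L_x^j$ in $2y_x$ and
  cut its paths at every vertex of $J_x$. Since $V_1\cap V_2\subseteq
  J_x$, each piece uses the edges of a single child $i$. By
  \eqref{eq:trace}, its ends lie in $H_i$. Let $L_i^j$ have one edge for
  each such piece, joining its ends. Then $L_i^j$ is routable in $2y_i$,
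  and $L_x^j$ is routable in $L_1^j+L_2^j$. This gives (S1).

  \emph{The sketches $C_i$.} In $\Gamma_x=O_x+2y_1+2y_2$, split off all
  vertices of $V_1\setminus H_1$ and then all vertices of
  $V_2\setminus H_2$. A vertex of $V_i\setminus H_i$ is interior to child
  $i$, so it is incident only to edges of $2y_i$ and to edges created
  from them. The result thus has the form $O_x+C_1+C_2$, where $C_i$ is a
  sketch on $H_i$ that is routable in $2y_i$. Connectivities within $J_x$
  are unchanged, so (iii) gives (S3).

  \emph{The sketches $A_2$ and $O_1$.} Start again from $\Gamma_x$ and
  split off only the vertices of $V_2\setminus H_2$. The result is
  $O_x+2y_1+A_2$, where $A_2$ is a sketch on $H_2$ that is routable in
  $2y_2$. Now split off all remaining vertices outside $V_1$. No edge of
  $2y_1$ is affected, so we obtain $O_1+2y_1$ with $O_1$ routable in
  $O_x+A_2$. This gives the first half of (S2). The edges of $O_1$ have
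  their ends in $V_1\cap(B_x\cup H_2)\subseteq B_1$. Splitting keeps
  degrees even, does not increase the number of edges, and preserves the
  connectivities within $V_1$. Hence (ii) and (iii) hold at the first
  child.

  The sketches $A_1$ and $O_2$ are obtained symmetrically. Every inner
  sketch that we gave to child $i$ is routable in $2y_i$, so (i) holds at
  both children.
\end{proof}

\paragraph{Analysis of the running time.}
There are at most $(Rn^2+1)^{2b^2}$ sketches on a given set of hubs, and
a state contains at most $2D$ of them. With~\eqref{eq:labels} and
$b\le n$, the number of states per node is
$(n/\epsilon)^{\Oof(\epsilon^{-1}k^2\log n)}$. Each condition concerns
networks on $J_x$ and is tested by inspecting at most $2^{4b}$ cuts.
This proves Theorem~\ref{thm:tw}(b).

\subsection{Minor-Free Graphs via Embedding}

The algorithm of Theorem~\ref{thm:minor} has three steps.
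\begin{description}
\item[1. Embedding Step:] Sample a graph $G'$ according to
  Theorem~\ref{thm:le}.
\item[2. Dynamic Programming Step:] Find a $(1+\epsilon)$-approximate
  solution to $(G',r)$ by Theorem~\ref{thm:tw}(b).
\item[3. Lifting Step:] Replace each copy of an edge $uv$ in this
  solution by its own copy of a shortest $u$--$v$ path of $G$.
\end{description}
Replacing edges by paths does not decrease any cut, so the output is
feasible. Lifting does not increase the length, because distances in
$G'$ are at least those in $G$. For the same reasons, the optimum $\OPT'$
in $G'$ is at least $\OPT$. Conversely, replacing the edges of an optimal
network in $G$ by shortest paths of $G'$ shows that
$\mathbb{E}[\OPT']\le(1+\epsilon)\OPT$. By Markov's inequality applied
to $\OPT'-\OPT$, we have $\OPT'\le(1+2\epsilon)\OPT$ with probability at
least $1/2$. In that event the output has length at most
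$(1+\epsilon)(1+2\epsilon)\OPT$.

\paragraph{Analysis of the running time.}
The second step dominates. With $k=\Oof(\epsilon^{-1}\log n)$ it takes
time $(n/\epsilon)^{\Oof(\epsilon^{-3}\log^3n)}$. This proves
Theorem~\ref{thm:minor}.

\section{A Structure Theorem for Steiner Network}\label{sec:structure}

It remains to prove Theorem~\ref{thm:structure}. We begin with a
property of arbitrary networks that does not involve lengths. We will
use it twice: to bound the number of paths added to an optimal solution,
and to choose the hubs of the resulting solution.

For a network $y$ in $G$, a node $x$ other than the root, and a vertex
$w\in V_x$, let
\[
  o_x(w)=\max\{\lambda_y(w,v):v\notin I_x\}.
\]
Thus $o_x(w)=\infty$ for $w\in B_x$. If $y$ is feasible and $w$ is active
at $x$, then $o_x(w)\ge a_x(w)$. We say that a vertex $h$ \emph{covers}
$w$ at $x$ if $\lambda_y(w,h)\ge o_x(w)$. In a forest, the boundary
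covers every vertex. With higher connectivity it need not, since the
paths from $w$ may be spread over several boundary vertices.

\begin{theorem}[Hub Property of Networks]\label{thm:hubs}
  Let $y$ be a network in $G$. For the nodes $x$ other than the root
  there are sets $H_x$ such that:
  \begin{itemize}
  \item[(H1)] $B_x\subseteq H_x\subseteq V_x$, and
    $H_x\subseteq H_1\cup H_2$ if $x$ is internal;
  \item[(H2)] every vertex of $V_x$ is covered at $x$ by a vertex of
    $H_x$;
  \item[(H3)] $|H_x|\le2b$.
  \end{itemize}
\end{theorem}

\begin{proof}
  If $h\in V_x$ covers $w$, then $o_x(h)\ge o_x(w)$ by~\eqref{eq:trans}.
  It follows, again by~\eqref{eq:trans}, that covering is transitive on
  $V_x$.

  We choose the sets from the leaves upward. At a leaf, $V_x$ covers
  itself. At an internal node, $H_1\cup H_2$ covers $V_x$, because
  $o_x(w)\le o_i(w)$ for $w\in V_i$. In either case, let $H_x$ be an
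  inclusion-minimal subset that still covers $V_x$. A boundary vertex is
  covered only by itself, so (H1) and (H2) hold. By minimality and
  transitivity, no vertex of $H_x$ covers another.

  To prove (H3), let $T$ be the tree of Theorem~\ref{thm:gh} and let
  $T_B$ be its smallest subtree that contains $B_x$. Call a vertex
  \emph{special} if it lies in $B_x$ or has degree at least three in
  $T_B$. There are at most $2b$ special vertices. They need not lie in
  $V_x$.

  We claim that every $w\in V_x$ is covered by a special vertex. Let
  $c=o_x(w)$. The claim is clear if $w\in B_x$ or $c=0$, so assume
  $w\in I_x$ and $c>0$. The set $K=\{v:\lambda_y(w,v)\ge c\}$ is a subtree
  of $T$, and all edges of $T$ that leave it have weight less than $c$.
  Suppose that $K$ contains no special vertex. By the definition of $c$,
  it contains a vertex $v\notin I_x$. As $v\notin B_x$, we have
  $v\notin V_x$.

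  At most two components of $T-K$ meet $B_x$, since otherwise $T_B$ would
  branch inside $K$. Call them $X$ and $X'$, using the empty set for a
  missing component. Each component is joined to $K$ by one edge of $T$,
  so $d_y(X)<c$ and $d_y(X')<c$. The set $W=V\setminus(X\cup X')$ contains
  no boundary vertex. It is therefore the disjoint union of
  $W^-=W\cap I_x$ and $W^+=W\setminus V_x$, and no edge of $G$ joins these
  two parts. Counting edges gives
  \[
    d_y(X\cup W^-)+d_y(X\cup W^+)
    =d_y(X)+d_y(X\cup W)=d_y(X)+d_y(X')<2c .
  \]
  Both sets on the left separate $w\in W^-$ from $v\in W^+$. This
  contradicts $\lambda_y(w,v)\ge c$ and proves the claim.

  Finally, suppose that two vertices $h,h'\in H_x$ with
  $o_x(h)\le o_x(h')$ are covered by the same special vertex. Then
  $\lambda_y(h,h')\ge o_x(h)$ by~\eqref{eq:trans}, so $h'$ covers $h$,
  which is impossible. Hence $|H_x|\le2b$.
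\end{proof}

\subsection{Proof of the Structure Theorem}

Let $y^*$ be an optimal network. We first enlarge it to a network $y$
such that
\begin{equation}\label{eq:merged}
  \lambda_y(u,\nu_x^c(u))\ge c
  \qquad\text{for all $x$, all $c$ and all $u\in U_x^c$.}
\end{equation}

Fix a node $x$ other than the root, and apply Theorem~\ref{thm:hubs} to
$y^*$. For each vertex $u$ active at $x$, choose a hub $h^*(u)$ that
covers it, so that $\lambda_{y^*}(u,h^*(u))\ge a_x(u)$. Start with
$z^x=0$ and consider $c=R,R-1,\dots,1$ in this order. While there is a
vertex $u\in U_x^c$ whose net point $p=\nu_x^c(u)$ satisfies
$\lambda_{y^*+z^x}(u,p)<c$, add $c$ copies of a shortest $u$--$p$ path to
$z^x$, and record a \emph{link} between $h^*(u)$ and $h^*(p)$.
Afterwards the two ends of the link have connectivity at least $c$,
by~\eqref{eq:trans}.

The links form a forest. Indeed, when a link is about to be recorded for
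the value $c$, the ends of every earlier link have connectivity at least
$c$, because the values decrease. If $h^*(u)$ and $h^*(p)$ were equal or
joined by a path of earlier links, then $u$ and $p$ would already have
connectivity at least $c$. Thus fewer than $2b$ additions are made at
$x$, over all values of $c$ together. By Lemma~\ref{lem:net}, each has
length at most $4\ell(y^*_x)/t$.

Let $y=y^*+\sum_xz^x$. This network is feasible and
satisfies~\eqref{eq:merged}. Every edge belongs to at most $D$ of the
sets $E_x$, so
\begin{equation}\label{eq:length}
  \ell(y)\le\OPT+\frac{8b}{t}\sum_x\ell(y_x^*)
  \le\Bigl(1+\frac{8bD}{t}\Bigr)\OPT=(1+\epsilon)\OPT .
\end{equation}

We now construct a plan that $y$ follows. Let the sets $H_x$ be those
given by Theorem~\ref{thm:hubs} for $y$, with the empty set at the root.
Fix a node $x$ other than the root. For each active vertex $u$, choose
$h(u)\in H_x$ with $\lambda_y(u,h(u))\ge a_x(u)$. As thresholds take $1$
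and those numbers $\lambda_y(h,h')+1$, for distinct $h,h'\in H_x$, that
are at most $R$. By~\eqref{eq:trans}, every connectivity between two hubs
occurs on a maximum spanning tree of the complete graph on $H_x$ weighted
by $\lambda_y$. So there are at most $|H_x|\le2b$ thresholds. Set
$\beta_j(p)=h(p)$ for all $j$ and all $p\in Z_x^{c_j}$. This defines a
label, and by (H1) the labels form a plan.

To verify~\eqref{eq:hub}, let $u$ be active at $x$, let $c$ be the
largest threshold not exceeding $a_x(u)$, and let $p=\nu_x^c(u)$. Then
$\alpha_x(u)=h(p)$. Consecutive vertices in the sequence
$h(u),u,p,h(p)$ have connectivity at least $c$, by~\eqref{eq:merged} and
because $u,p\in U_x^c$. Hence $\lambda_y(h(u),h(p))\ge c$. If this
connectivity were less than $a_x(u)$, then $\lambda_y(h(u),h(p))+1$ would
be a threshold greater than $c$ and at most $a_x(u)$, contrary to the
choice of $c$. So it is at least $a_x(u)$, and~\eqref{eq:trans} gives
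$\lambda_y(u,\alpha_x(u))\ge a_x(u)$.

By Observation~\ref{obs:plan}, $y$ follows the plan. It still does so
after its multiplicities are reduced to at most $R$, since no local
requirement exceeds $R$. Together with~\eqref{eq:length}, this proves the
Structure Theorem.\qed

\section{Conclusion and Outlook}

We have shown that neither the size of the requirements nor the pattern
of the pairs prevents a $(1+\epsilon)$-approximation for \network{} in
minor-free graphs. In particular, the problem is not APX-hard in planar,
bounded-genus or minor-free graphs unless NP has randomized
quasi-polynomial-time algorithms. The excluded minor enters only through
Theorem~\ref{thm:le}. Any class of graphs with such an embedding into
polylogarithmic treewidth has a quasi-polynomial scheme by
Theorem~\ref{thm:tw}(b).

Two questions remain. First, our scheme for minor-free graphs is not
polynomial, and we do not obtain a PTAS for arbitrary requirements even
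in planar graphs. The contraction framework of~\cite{BDT,BKM} does not
give one directly, since restoring a contracted edge may take as many
copies as the largest requirement. An approach through embeddings would
need states of $\Oof(\log n)$ bits, which is less than one of our
sketches takes. Second, we buy repeated edges when we scale requirements,
when we join terminals to net points, and when we lift a solution from
$G'$. Our results therefore do not cover the version of the problem in
which the number of copies of each edge is bounded.

\end{document}
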